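\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{xspace}
\usepackage{cite}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{observation}{Observation}
\newtheorem{oq}{Open Question}

\newcommand{\congestSTD}{\textsc{Congest}\xspace}
\newcommand{\congest}[1]{\textsc{Congest}\ensuremath{(#1)}\xspace}
\newcommand{\yes}{\textsc{Yes}\xspace}
\newcommand{\no}{\textsc{No}\xspace}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\fed}{\,\|\,}

\begin{document}
\begin{titlepage}
\title{Fooling Views on Trees: A Near-Logarithmic Lower Bound\\ for Distributed Triangle Detection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
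We prove that triangle detection in the \congestSTD model requires $\Omega(\log n/\log\log n)$ rounds, even for randomized algorithms. The best previous bound was $\Omega(\log\log n)$. Our bound follows from the second of two results on randomized algorithms that use $T$ rounds and $B$-bit messages:
\begin{enumerate}
\item On graphs of maximum degree $2$, we have $TB=\Omega(\log n)$.
\item On graphs of maximum degree $\Delta\ge3$, we have $TB=\Omega(\Delta)$ unless $T=\Omega(\log_\Delta n)$. This holds even if the network is a tree with at most one added edge.
\end{enumerate}
Together they determine the randomized round complexity on planar graphs for every bandwidth $B\le n$: it is $\Theta(\log n/B+\log n/\log(B\log n))$. Whether general graphs require $\Omega(\log n)$ rounds in \congestSTD remains open. We show that such a bound would need graphs of arboricity at least $\log^{2-o(1)}n$.
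\end{abstract}
\thispagestyle{empty}
\end{titlepage}

\section{Introduction}

Suppose that the friendships among $n$ people form a tree, except that one extra friendship may close a triangle. Everybody knows the names of their own friends, and may pass each of them a note of $B=O(\log n)$ bits once a day. How long can the triangle stay unnoticed?

This is a very special case of triangle detection in the \congestSTD model. With notes of unlimited length, one day is enough for any network. With short notes, the general problem can be solved in $\widetilde O(n^{1/3})$ rounds~\cite{IL17,CS19}, and lower bounds have been hard to come by. Abboud, Censor-Hillel, Khoury and Lenzen~\cite{ACKL} proved the first ones and put forward the following question.

\begin{oq}[\cite{ACKL}]\label{oq:main}
How many \congestSTD rounds does it take to detect a triangle?
\end{oq}

The strongest lower bound known to us is $\Omega(\log\log n)$, due to Assadi and Sundaresan~\cite{AS25}; see~\cite{CH22} for a survey and~\cite{CE26} for a recent account. We raise it to $\Omega(\log n/\log\log n)$. This bound already holds for the puzzle above, and there it is tight.

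\subsection{Prior lower bound techniques and their limits}

The two classical methods do not apply. Locality arguments~\cite{Linial92} ignore the bandwidth, so they cannot exclude even a single round. Reductions from two-party communication complexity fail because, for any split of the nodes, one of the two parties sees the whole triangle~\cite{DKO14}. This uses the standard assumption, called $KT_1$, that nodes know the identifiers (IDs) of their neighbors. We make this assumption throughout.

Abboud et al.~\cite{ACKL} introduced \emph{fooling views} to get around both obstacles. They showed that deterministic algorithms need $\Omega(\log^* n)$ rounds when $B=1$, and that deterministic one-round triangle membership needs $B=\Omega(\Delta\log n)$ when the maximum degree $\Delta$ is at most $n^{1-\Omega(1)}$. Fischer, Gonen, Kuhn and Oshman~\cite{FGKO18} improved the first bound to $\Omega(\log n)$, still for deterministic algorithms. Both proofs confuse a triangle with a $6$-cycle. These instances cannot give a superconstant bound in \congestSTD, because a node of degree $2$ can send its whole neighborhood in $O(1)$ rounds.

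To handle longer messages, Fischer et al.\ hid the two triangle edges at a node among many decoy edges. A mutual information argument then shows that one-round randomized detection needs $B=\Omega(\Delta)$. Assadi and Sundaresan~\cite{AS25} nested decoys recursively and eliminated the rounds one at a time. Each eliminated round shrinks the instance polynomially, which leads to $\Omega(\log\log n)$. They proposed $\Omega(\log n)$ as a realistic target, and expected that it would take new techniques. There is also a ceiling: a bound of $n^{\Omega(1)}$~\cite{EFFKO}, or even $n^{\Omega(1/\log\log n)}$~\cite{AS25}, would imply circuit lower bounds that are currently out of reach.

\subsection{Our contribution}

Our lower bounds hold for $T$-round algorithms with shared randomness and two-sided error.
\begin{enumerate}
\item On graphs of maximum degree $2$, triangle detection requires $TB=\Omega(\log n)$ (Section~\ref{sec:two}). This extends the $B=1$ bound of~\cite{FGKO18} to randomized algorithms.
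\item On graphs of maximum degree $\Delta\ge3$, it requires $T=\Omega(\min\{\Delta/B,\ \log_\Delta n\})$ (Section~\ref{sec:main}). The best choice of $\Delta$ gives $T=\Omega(\log n/\log(B\log n))$, which is $\Omega(\log n/\log\log n)$ in \congestSTD.
\end{enumerate}
The second item is our main result. Appendix~\ref{sec:patterns} extends it from the triangle to every fixed connected graph that contains a cycle.

Section~\ref{sec:upper} shows that these bounds are tight on planar graphs for every bandwidth. If the IDs come from a range of size at least $n^2$, then even the leading constant is right in \congestSTD: planar graphs take $(\frac12+o(1))\log n/\log\log n$ rounds. For general graphs we fall short of the $\Omega(\log n)$ target of~\cite{AS25} by a factor of $\log\log n$.

The proof of the main result does not eliminate rounds. We run the algorithm on the infinite $\Delta$-regular tree with random IDs, and look at a node $v$ with two neighbors $u$ and $w$. Altogether, $v$ sends only $TB$ bits to $u$, and $\Delta-1$ neighbors compete for them. We show that the messages from $w$ can therefore affect what $u$ sees by only $TB/(\Delta-1)$ bits, summed over all rounds. The initial exchange of IDs is not charged in this count.

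Now close the path $u,v,w$ into a triangle, keeping the subtrees that hang from it. If the edge $vw$ had no effect at all on what $u$ hears from $v$ and from $w$, then $u$ would see exactly what it sees in the tree. The difficulty is that our estimate is approximate and is proved for the tree. It applies to $v$ and $w$ only as long as they, too, see what they would see in the tree. A round-by-round comparison could lose a constant factor in every round. We avoid this by defining a fooling view through a \emph{pointwise} inequality, and by considering the first moment at which one of the three nodes has a view that is not fooling. The whole comparison then loses a constant factor once.

\subsection{Further related work}

\paragraph{Ideas that we borrow.}
The $6$-cycle argument of Section~\ref{sec:two} is an averaged form of the one in~\cite{ACKL,FGKO18}. Decoy edges, and spreading information over them by the chain rule, come from~\cite{FGKO18,AS25}. We use the rectangle property of protocols~\cite{KN97}, and we write it in the language of causal conditioning and directed information~\cite{Massey90,Kramer98}. Our fooling condition can be read as an approximate version of the non-signaling condition from the study of nonlocal games. No results from that area are needed.

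\paragraph{Sparse graphs.}
Korhonen and Rybicki~\cite{KR17} list the triangles of a $d$-degenerate graph in $O(d+\log n)$ rounds, using the peeling procedure of Barenboim and Elkin~\cite{BE10}. Huang, Pettie, Zhang and Zhang~\cite{HPZZ} list triangles in $O(\Delta/\log n+\log\log\Delta)$ rounds, and give optimal protocols for set disjointness with small error. Our upper bounds combine these known tools.

\section{Model and Definitions}\label{sec:model}

The network has $n$ nodes with distinct IDs in $[N]$, where $n\le N\le n^{O(1)}$. A node initially knows $n$, $N$, its own ID and the IDs of its neighbors. In the \congest{B} model~\cite{Peleg00}, in each of $T\ge1$ synchronous rounds, every node sends a message of $B\ge1$ bits to each neighbor, possibly a different one to each. (Allowing shorter messages or silence amounts to increasing $B$ by one.) The \congestSTD model is the case $B=\Theta(\log n)$. Nodes have access to shared randomness. Logarithms are to base $2$.

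\begin{definition}[Triangle Detection]
An algorithm \emph{accepts} a graph if some node outputs \yes. It solves triangle detection if, for every assignment of IDs, it accepts each graph that contains a triangle with probability at least $2/3$, and each triangle-free graph with probability at most $1/3$.
\end{definition}

In \emph{triangle membership}, every node must report whether it lies in a triangle. An algorithm that does so with probability $2/3$ also solves detection, so our lower bounds apply to it.

\begin{observation}\label{ob:coins}
Let $G^+$ and $G^-$ be graphs on the same $n$ nodes, of which only $G^+$ contains a triangle. Choose distinct IDs uniformly at random. By averaging, the random bits of any algorithm for triangle detection can be fixed so that
\[
\Pr[G^+\text{ is accepted}]-\Pr[G^-\text{ is accepted}]\ge 1/3 .
\]
The IDs of any $s$ given nodes are within total variation distance $s^2/(2N)$ of independent uniform IDs.
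\end{observation}

From now on, ``independent IDs'' means independent and uniform in $[N]$. Such IDs may repeat, so we extend the deterministic algorithm as follows. A node refers to its edges by the IDs of its neighbors. If it sees a repeated ID, or any history on which the algorithm is undefined, it sends zeros and outputs \no. The algorithm can then be run on any locally finite graph with any IDs, and it does not depend on an ordering of the edges.

It is convenient to add a round $0$, in which every node sends its ID to its neighbors, and a round $T+1$, in which all messages are empty. The message that a node sends in round $t$ then depends only on its ID and on the messages it received in earlier rounds. Induction on $t$ gives the usual locality statement.

\begin{observation}\label{ob:local}
The messages that a node sends in round $t$ are determined by its ID, the edges incident to nodes at distance less than $t$ from it, and the IDs of their endpoints. Its output is determined in the same way by the edges incident to nodes at distance at most $T$.
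\end{observation}

\section{A Round Lower Bound for Triangle Detection with \texorpdfstring{$\Delta=2$}{Delta = 2}}\label{sec:two}

We begin with the easier of the two bounds. It is independent of Section~\ref{sec:main}, and it is the stronger one when $B$ is very small.

\begin{theorem}\label{thm:two}
For sufficiently large $n$, every $T$-round algorithm for triangle detection in \congest{B} has $TB\ge(\log n)/200$, even on graphs of maximum degree $2$.
\end{theorem}

An algorithm that accepts triangles must accept a $6$-cycle with some small probability, and we can afford many $6$-cycles.

\begin{lemma}\label{lem:hex}
If a deterministic algorithm accepts a triangle with independent IDs with probability $\alpha$, then it accepts a $6$-cycle with independent IDs with probability at least $(\alpha\,2^{-6TB}/3)^8$.
\end{lemma}

\begin{proof}
Call the nodes of the triangle $u,v,w$. By symmetry, $u$ outputs \yes with probability at least $\alpha/3$. There are at most $2^{6TB}$ possibilities for the messages of rounds $1,\dots,T$. Hence there is a set $S\subseteq[N]^3$ of density $\mu\ge\alpha\,2^{-6TB}/3$ such that all ID triples in $S$ lead to the same messages in these rounds and make $u$ output \yes.

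Let $u_0,u_1,v_0,v_1,w_0,w_1$ be independent IDs. By the Cauchy--Schwarz inequality, an event of probability $\rho$ holds for two independent copies of one coordinate, with the other coordinates shared, with probability at least $\rho^2$. Applying this three times shows that all eight triples $(u_i,v_j,w_k)$ lie in $S$ with probability at least $\mu^8$.

Suppose that they do, and consider the cycle $(u_0,v_0,w_0,u_1,v_1,w_1)$. Every node has one neighbor with each of the other two letters. Its initial knowledge is thus the same as in one of the eight triangles. By induction on the rounds, every node sends and receives the messages common to $S$. In particular, $u_0$ outputs \yes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Let $G^+$ consist of one triangle, $K=\lfloor n^{1/3}\rfloor$ disjoint $6$-cycles, and isolated nodes. Obtain $G^-$ by deleting an edge of the triangle, and apply Observation~\ref{ob:coins}. The IDs of the non-isolated nodes are within distance $o(1)$ of independent. Nodes outside the triangle have the same outputs in both graphs. So $1/3\le\alpha+o(1)$, with $\alpha$ as in Lemma~\ref{lem:hex}, and hence $\alpha\ge1/4$.

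If $TB<(\log n)/200$, then each $6$-cycle with independent IDs is accepted with probability at least $12^{-8}n^{-0.24}$. Since $Kn^{-0.24}\to\infty$, the graph $G^-$ is accepted with probability $1-o(1)$. This contradicts Observation~\ref{ob:coins}.
\end{proof}

\section{A Round Lower Bound for Triangle Detection with Arbitrary Bandwidth}\label{sec:main}

This section proves our main theorem. Write $M=\min\{n,\sqrt N\}$. Thus $M\ge\sqrt n$ always, and $M=n$ when $N\ge n^2$.

\begin{theorem}\label{thm:main}
Let $\Delta\ge3$ be an integer with $10^4\Delta^T\le M$. Every $T$-round algorithm for triangle detection in \congest{B} has $TB\ge\Delta/1000$. This holds even if the network is promised to have maximum degree at most $\Delta$ and to be a tree with at most one added edge.
\end{theorem}

\begin{corollary}\label{cor:main}
Every $T$-round algorithm for triangle detection in \congest{B} satisfies
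\[
B=\Omega\!\left(\frac{M^{1/T}}{T}\right)
\qquad\text{and}\qquad
T\ge\frac{\log M-14}{\log(B\log n)+10},
\]
even on trees with at most one added edge. In particular, triangle detection in \congestSTD requires $\Omega(\log n/\log\log n)$ rounds.
\end{corollary}

\begin{proof}
Let $\Delta=\lfloor(M/10^4)^{1/T}\rfloor$. Then $\Delta\le1000\,TB$, by Theorem~\ref{thm:main} if $\Delta\ge3$ and trivially otherwise. Hence $(M/10^4)^{1/T}\le1001\,TB$, which is the first bound. If $T\le\log n$, taking logarithms gives the second bound. If $T>\log n$, the second bound is trivial.
\end{proof}

For the rest of the section, fix $\Delta\ge 3$ and a deterministic $T$-round algorithm, and set
\[
\delta=\frac{TB}{\Delta-1}.
\]
IDs are independent until the final step. In Section~\ref{sec:tree} we define fooling views and show that a node of the regular tree has them with probability $1-O(\delta)$. In Section~\ref{sec:triangle} we transfer this to a triangle and deduce the theorem.

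\subsection{Fooling views on the regular tree}\label{sec:tree}

We write $x=(x_0,x_1,\dots)$ for the messages sent over an edge and $y=(y_0,y_1,\dots)$ for those received. Prefixes are denoted by $x_{\le t}$ and $x_{<t}$.

\begin{definition}\label{def:strategy}
A \emph{strategy} $\tau$ is a randomized rule for choosing each outgoing message $x_t$ from $x_{<t}$ and $y_{<t}$. We write $\tau_t(x\fed y)$ for the probability that it sends $x_{\le t}$ when it is fed $y_{<t}$. Equivalently, a strategy is a sequence of nonnegative functions $\tau_t$ of $(x_{\le t},y_{<t})$ with $\tau_{-1}=1$ and $\sum_{x_t}\tau_t(x\fed y)=\tau_{t-1}(x\fed y)$.
\end{definition}

A mixture of strategies is a strategy. Any two strategies $\tau,\tau'$ can talk to each other, and summing out the messages from the latest round backwards gives
\begin{equation}\label{eq:talk}
\sum_{x_{\le t},\,y_{\le t}}\tau_t(x\fed y)\,\tau'_t(y\fed x)=1 .
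\end{equation}

We build networks from two kinds of pieces. A \emph{free edge} of a piece is an edge whose other endpoint lies outside it.

\begin{definition}
A \emph{branch} is an infinite rooted tree in which every node has $\Delta-1$ children and the root also has one free edge. With independent IDs, the algorithm turns a branch into a strategy for its free edge, which we call $\sigma$.

A \emph{junction} is a root that has two free edges and is attached to $\Delta-2$ branches. We write $J_t(x,x'\fed y,y')$ for the probability that it sends $x_{\le t}$ and $x'_{\le t}$ on its free edges when it is fed $y_{<t}$ and $y'_{<t}$.
\end{definition}

The following rectangle property holds by induction on the rounds.

\begin{observation}\label{ob:rect}
Split a network into node-disjoint pieces. For each piece, prescribe the messages that it sends on its free edges, either up to round $t-1$ or up to round $t$. The prescribed messages occur if and only if each piece, when fed its prescribed incoming messages, sends its prescribed outgoing messages. This is a separate condition on the IDs of each piece. Hence its probability is a product over the pieces, and conditioning on it affects each piece only through that piece's own condition.
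\end{observation}

For $0\le t\le T+1$, the \emph{$t$-view} of a junction is $r=(x_{\le t},y_{<t},x'_{\le t},y'_{<t})$. It lists what the junction has sent on its free edges up to round $t$, and what it had received there before sending. The part $h=(x_{\le t},y_{<t})$ that concerns one edge is a \emph{$t$-history}. The $(T+1)$-view contains all messages on both edges, and we call it the \emph{full view}.

Consider a node $z$ of the infinite $\Delta$-regular tree, with edges numbered $0,\dots,\Delta-1$. Let $X^j$ and $Y^j$ be the sequences that $z$ sends and receives on edge $j$, and let $A=(X^0,Y^0)$. Cutting edge $0$ leaves two branches. Cutting edges $0$ and $1$ leaves a junction and two branches. Let $p_t$ be the distribution of the $t$-view of this junction, and let $p=p_{T+1}$. Observation~\ref{ob:rect} gives
\begin{align}
\Pr[A\text{ extends }h]&=\sigma_t(x\fed y)\,\sigma_{t-1}(y\fed x),\label{eq:edge}\\
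p_t(r)&=J_t(x,x'\fed y,y')\,\sigma_{t-1}(y\fed x)\,\sigma_{t-1}(y'\fed x').\label{eq:p}
\end{align}

We compare $p$ with a distribution in which the branch behind edge $1$ has no influence on $A$. For each value $a$ of $A$, let $\tau^a$ be the strategy that chooses $x'_t$ according to the distribution of $X^1_t$ given $A=a$, $X^1_{<t}=x'_{<t}$ and $Y^1_{<t}=y'_{<t}$. If this condition has probability zero, the choice is arbitrary. Define
\[
q(a,x',y')=\Pr[A=a]\;\tau^a_T(x'\fed y')\;\sigma_T(y'\fed x').
\]
That is, we first sample all of $A$, and then let $\tau^A$ talk to a fresh branch. By~\eqref{eq:talk}, $q$ is a probability distribution on full views. Below, $\HH$, $\II$ and $\DD$ denote entropy, mutual information and Kullback--Leibler divergence, in bits.

\begin{lemma}[One neighbor has little influence]\label{lem:kl}
$\DD(p\fed q)\le\delta$.
\end{lemma}

\begin{proof}
Let $F_0$ consist of the ID of $z$ and the IDs in the branch behind edge $0$, down to depth $T$. Deeper IDs do not affect the messages on that edge. Let
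\[
F_t=(F_0,\,Y^1_{<t},\dots,Y^{\Delta-1}_{<t}).
\]
From $F_t$ one can simulate $z$ and the branch behind edge $0$, so $F_t$ determines $X^j_{\le t}$ for every $j$.

Fix a value of $F_{t+1}$, with incoming sequences $y^j$ and resulting outgoing sequences $x^j$. By Observation~\ref{ob:rect}, its probability is the probability of the value of $F_0$ times $\prod_{j\ge1}\sigma_t(y^j\fed x^j)$. Dividing by the same expression for $F_t$ shows that
\begin{equation}\label{eq:indep}
\text{given $F_t$, the messages $Y^1_t,\dots,Y^{\Delta-1}_t$ are independent,}
\end{equation}
and that $\Pr[Y^j_t=y^j_t\mid F_t]=\sigma_t(y^j\fed x^j)/\sigma_{t-1}(y^j\fed x^j)$. The latter ratios telescope, so
\[
\mathbb{E}\big[-\log\sigma_T(Y^1\fed X^1)\big]=\sum_{t=0}^T\HH(Y^1_t\mid F_t).
\]
On the other hand, the chain rule and the definition of $\tau^a$ give
\[
p(a,x',y')=\Pr[A=a]\;\tau^a_T(x'\fed y')\prod_{t=0}^T\Pr\big[Y^1_t=y'_t\;\big|\;A=a,\ X^1_{\le t}=x'_{\le t},\ Y^1_{<t}=y'_{<t}\big].
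\]
The first two factors cancel in $p/q$. Since $F_t$ determines $X^1_{\le t}$ and $Y^1_{<t}$, and conditioning does not increase entropy,
\begin{equation}\label{eq:kl}
\DD(p\fed q)=\sum_{t=0}^T\Big(\HH(Y^1_t\mid F_t)-\HH(Y^1_t\mid A,X^1_{\le t},Y^1_{<t})\Big)\le\sum_{t=0}^T\II(Y^1_t;A\mid F_t).
\end{equation}
The edges $1,\dots,\Delta-1$ are symmetric. By~\eqref{eq:indep} and subadditivity of entropy,
\begin{align*}
(\Delta-1)\,\II(Y^1_t;A\mid F_t)=\sum_{j=1}^{\Delta-1}\II(Y^j_t;A\mid F_t)
&\le\II(Y^1_t,\dots,Y^{\Delta-1}_t;A\mid F_t)\\
&=\HH(A\mid F_t)-\HH(A\mid F_{t+1}).
\end{align*}
Summing over $t$ and using~\eqref{eq:kl}, we obtain $(\Delta-1)\,\DD(p\fed q)\le\HH(A\mid F_0)$. Finally, $F_0$ contains $X^0_0$, and $Y^0$ is determined by $F_0$ and $X^0$. Given $F_0$, the variable $A$ is thus determined by the $TB$ bits $X^0_1,\dots,X^0_T$. Hence $\HH(A\mid F_0)\le TB$.
\end{proof}

We next turn this average statement into a pointwise one. For a $t$-history $h$, let $\tau^h$ be the mixture of the strategies $\tau^a$, where $a$ is distributed as $A$ conditioned on extending $h$. If $h$ has probability zero, let $\tau^h$ be any fixed strategy.

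\begin{definition}[Fooling view]\label{def:fool}
Let $0\le t\le T$. A $t$-view $r=(x_{\le t},y_{<t},x'_{\le t},y'_{<t})$ is \emph{fooling} if
\begin{equation}\label{eq:fool}
J_t(x,x'\fed y,y')\le2\,\sigma_t(x\fed y)\,\tau^h_t(x'\fed y'),\qquad\text{where }h=(x_{\le t},y_{<t}),
\end{equation}
and the same inequality holds with the roles of the two edges exchanged. The empty $(-1)$-view is fooling by convention.
\end{definition}

So, up to a factor of $2$, a junction with a fooling view behaves on either edge like a branch, whatever it is fed on the other edge.

\begin{lemma}[Most views are fooling]\label{lem:most}
Under $p$, the probability that the $t$-view is not fooling for some $t\le T$ is at most $8\delta$.
\end{lemma}

\begin{proof}
Let $q_t$ be the distribution of the $t$-view under $q$. Sum out the later messages on edge $1$, and then sum over the values $a$ that extend $h$. By~\eqref{eq:edge},
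\begin{align*}
q_t(r)&=\Pr[A\text{ extends }h]\;\tau^h_t(x'\fed y')\,\sigma_{t-1}(y'\fed x')\\
&=\sigma_t(x\fed y)\,\tau^h_t(x'\fed y')\cdot\sigma_{t-1}(y\fed x)\,\sigma_{t-1}(y'\fed x').
\end{align*}
Comparing with~\eqref{eq:p}, every $t$-view $r$ that violates~\eqref{eq:fool} has $p_t(r)\ge2q_t(r)$.

Let $\mathcal E$ be the set of full views that violate~\eqref{eq:fool} at some time $t\le T$, and put $P=p(\mathcal E)$ and $Q=q(\mathcal E)$. Partitioning $\mathcal E$ according to the earliest violating view gives $P\ge2Q$. Suppose that $P>0$. Lemma~\ref{lem:kl}, the data processing inequality, and $\ln s\ge1-1/s$ give
\[
\delta\ln2\ \ge\ P\ln\frac PQ+(1-P)\ln\frac{1-P}{1-Q}\ \ge\ P\Big(\ln\frac PQ+\frac QP-1\Big)\ \ge\ P\Big(\ln2-\frac12\Big).
\]
The last step uses that $\ln s+1/s$ is increasing for $s\ge1$. Hence $P\le4\delta$. As $p$ is invariant under exchanging the two edges, the same bound holds for the second inequality in Definition~\ref{def:fool}.
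\end{proof}

\subsection{Triangles and trees}\label{sec:triangle}

Take three junctions with roots $u,v,w$, and join their free edges into a triangle. Let $R_t(u)$, $R_t(v)$ and $R_t(w)$ be their $t$-views. The next lemma says that if two of the nodes have been fooled so far, then the third sees nothing that would be unlikely in the tree.

\begin{lemma}[Two fooled nodes fool the third]\label{lem:third}
For every $0\le t\le T+1$ and every $t$-view $r$,
\[
\Pr\big[R_t(u)=r,\text{ and both }R_{t-1}(v)\text{ and }R_{t-1}(w)\text{ are fooling}\big]\le4\,p_t(r).
\]
\end{lemma}

\begin{proof}
Write $m_{uv}$ for the sequence sent from $u$ to $v$, and so on. The view $r$ prescribes $m_{uv},m_{uw}$ up to round $t$, and $m_{vu},m_{wu}$ up to round $t-1$. Prescribe in addition $m_{vw},m_{wv}$ up to round $t-1$. This determines $R_{t-1}(v)$ and $R_{t-1}(w)$. By Observation~\ref{ob:rect}, the prescribed messages occur with probability
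\[
J_t(m_{uv},m_{uw}\fed m_{vu},m_{wu})\cdot
J_{t-1}(m_{vu},m_{vw}\fed m_{uv},m_{wv})\cdot
J_{t-1}(m_{wu},m_{wv}\fed m_{uw},m_{vw}).
\]
Let $g$ and $h$ be the $(t-1)$-histories of $v$ and $w$ on their edges to $u$. Both are determined by $r$ alone. If $R_{t-1}(v)$ and $R_{t-1}(w)$ are fooling, then by~\eqref{eq:fool} the product of the last two factors is at most
\[
4\,\sigma_{t-1}(m_{vu}\fed m_{uv})\,\sigma_{t-1}(m_{wu}\fed m_{uw})\cdot
\tau^g_{t-1}(m_{vw}\fed m_{wv})\,\tau^h_{t-1}(m_{wv}\fed m_{vw}).
\]
Now sum this upper bound over all $m_{vw}$ and $m_{wv}$. By~\eqref{eq:talk}, the product of the two $\tau$ factors sums to $1$. What remains, including the factor $J_t$, is $4p_t(r)$ by~\eqref{eq:p}.
\end{proof}

\begin{lemma}[The whole triangle is fooled]\label{lem:all}
With probability at least $1-96\delta$, the views $R_t(u)$, $R_t(v)$ and $R_t(w)$ are fooling for all $t\le T$.
\end{lemma}

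\begin{proof}
Let $\mathcal B_t$ be the set of $t$-views that are not fooling, but all of whose prefixes at earlier times are fooling. Lemma~\ref{lem:most} says that $\sum_{t\le T}p_t(\mathcal B_t)\le8\delta$.

Suppose that some view in the triangle is not fooling, and let $t$ be the first time at which this happens. Then one of the three nodes has its $t$-view in $\mathcal B_t$, while the $(t-1)$-views of the other two are fooling. By Lemma~\ref{lem:third} and a union bound, this has probability at most $3\cdot4\sum_{t\le T}p_t(\mathcal B_t)\le96\delta$.
\end{proof}

It remains to pass to finite graphs, and to account for nodes outside the triangle, which may also output \yes.

A \emph{block} is a junction cut off below depth $T$, with a path of $T+1$ further nodes attached to one of its leaves. The last node of this path has depth $2T+1$ and is called the \emph{tip}. The path serves only to make our graphs connected. A block raises an \emph{alarm} if one of its nodes of depth at most $T$ outputs \yes. We use two gadgets.
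\begin{itemize}
\item The \emph{triangle gadget} consists of three blocks whose roots form a triangle.
\item The \emph{tree gadget} consists of one block whose two free edges are attached to two branches, each cut off below depth $T$.
\end{itemize}
A block has $(\Delta-1)^T+T+1\le2\Delta^T$ nodes, and a cut-off branch has at most $2\Delta^T$ nodes. So each gadget has at most $6\Delta^T$ nodes.

By Observation~\ref{ob:local}, cutting off below depth $T$ and attaching the path do not change the messages on the free edges. Hence the full view of the block in the tree gadget has distribution $p$, and Lemmas~\ref{lem:third} and~\ref{lem:all} apply to the triangle gadget. By the same observation, alarms are not affected by anything that we attach to the tips.

\begin{lemma}\label{lem:alarm}
Let $\alpha$ be the probability of an alarm in the tree gadget. The probability of an alarm in the triangle gadget is at most $96\delta+12\alpha$.
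\end{lemma}

\begin{proof}
For a full view $r=(x,y,x',y')$, let $f(r)$ be the probability that a block that is fed $y,y'$ raises an alarm, conditioned on its sending $x,x'$. Put $f(r)=0$ if this condition has probability zero. In either gadget, condition on all messages between the pieces. By Observation~\ref{ob:rect}, a block with full view $r$ then raises an alarm with probability $f(r)$. Thus $\alpha=\sum_r p(r)f(r)$.

By Lemma~\ref{lem:third} with $t=T+1$, the probability that the block of $u$ raises an alarm while $R_T(v)$ and $R_T(w)$ are fooling is at most $\sum_r4p(r)f(r)=4\alpha$. The same holds for the other two blocks. Adding the failure probability from Lemma~\ref{lem:all} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take one triangle gadget and $100$ tree gadgets. They have $s\le606\Delta^T\le0.0606\,M$ nodes in total. Add $n-s$ further nodes, and join these nodes and one tip from each gadget into a single path. Call the result $G^+$, and obtain $G^-$ by deleting one edge of the triangle. Then $G^-$ is a tree, and both graphs have maximum degree $\Delta$.

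Fix the random bits as in Observation~\ref{ob:coins}, and define $\alpha$ for the resulting deterministic algorithm. The IDs in the gadgets are within distance $s^2/(2N)<0.002$ of independent.

An alarm in any tree gadget makes the algorithm accept $G^-$. With independent IDs, these $100$ alarms are independent. Therefore
\[
\tfrac13\le1-\Pr[G^-\text{ is accepted}]\le(1-\alpha)^{100}+0.002 .
\]
So $e^{-100\alpha}\ge0.331$, and hence $\alpha<1/90$.

By Observation~\ref{ob:local}, nodes at distance more than $T$ from the triangle have the same outputs in $G^+$ and $G^-$. So if $G^+$ is accepted and $G^-$ is not, there is an alarm in the triangle gadget of $G^+$. By Lemma~\ref{lem:alarm},
\[
\tfrac13\le96\delta+12\alpha+0.002<96\delta+0.14 .
\]
It follows that $\delta>1/600$, and $TB=\delta(\Delta-1)\ge\Delta/1000$.
\end{proof}

\section{Matching Upper Bounds for Sparse Graphs}\label{sec:upper}

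We now show that the bounds above cannot be improved on sparse graphs. Recall that in a graph of arboricity at most $\lambda$, every subgraph on $s$ nodes has at most $\lambda s$ edges. For planar graphs we may take $\lambda=3$.

\begin{theorem}\label{thm:upper}
Suppose that the network has arboricity at most a known value $\lambda\ge1$. Let $d>2\lambda$ be an integer, and let $\ell=\lceil\log n/\log(d/(2\lambda))\rceil$. Triangle detection in \congest{B} can be solved
\begin{enumerate}
\item[(a)] deterministically in $\ell-1+\big\lceil d\lceil\log(N+1)\rceil/B\big\rceil$ rounds;
\item[(b)] with error probability at most $1/n$ in $\ell+O(\log d+(d+\log n)/B)$ rounds.
\end{enumerate}
\end{theorem}

We use the following result of Huang et al.~\cite[Table~1]{HPZZ}. Two parties with shared randomness, each holding a set of size at most $d$, can decide whether their sets are disjoint with error probability $2^{-E}$ by exchanging $O(d+E)$ bits in $O(\log d)$ messages. For $E=\lceil3\log n\rceil$, running this protocol over an edge takes $O(\log d+(d+\log n)/B)$ rounds.

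\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We peel the graph as in~\cite{BE10,KR17}. Let $V_0$ be the set of all nodes, and let $V_{i+1}$ be the set of nodes of $V_i$ with more than $d$ neighbors in $V_i$. If $V_{i+1}$ is nonempty, then $d|V_{i+1}|<2\lambda|V_i|$. Hence $V_\ell$ is empty. Each node knows from its degree whether it is in $V_1$, and in round $i\le\ell-1$ it announces whether it is in $V_i$. After these rounds, each node $v\in V_i\setminus V_{i+1}$ knows the set $S(v)$ of its neighbors in $V_i$, and $|S(v)|\le d$.

If $u,v,w$ form a triangle and $w$ is peeled no earlier than $u$ and $v$, then $w\in S(u)\cap S(v)$. Conversely, if $u$ and $v$ are adjacent, any element of $S(u)\cap S(v)$ completes a triangle. For (a), each node sends its set to its neighbors. For (b), we run the disjointness protocol on every edge and take a union bound.
\end{proof}

\begin{corollary}\label{cor:tight}
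The following hold for randomized triangle detection.
\begin{enumerate}
\item[(i)] On planar graphs, for $1\le B\le n$, the round complexity is $\Theta\big(\frac{\log n}{B}+\frac{\log n}{\log(B\log n)}\big)$.
\item[(ii)] On planar graphs with $N\ge n^2$, the round complexity in \congestSTD is $(\frac12+o(1))\frac{\log n}{\log\log n}$.
\item[(iii)] On planar graphs with $N\ge n^2$, the least bandwidth that allows $T$ rounds is between $\Omega(n^{1/T}/T)$ and $O(n^{1/T}\log n)$.
\item[(iv)] For any constant $\varepsilon\in(0,1)$, on graphs of arboricity at most $\log^{2-\varepsilon}n$, the round complexity in \congestSTD is $\Theta\big(\frac{\log n}{\log\log n}\big)$.
\item[(v)] On arbitrary graphs of maximum degree $\Delta$, where $\log n\log\log n\le\Delta\le\frac{\log^2n}{\log\log n}$, the round complexity in \congestSTD is $\Theta(\Delta/\log n)$.
\end{enumerate}
\end{corollary}

\begin{proof}
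The lower bounds follow from Theorems~\ref{thm:two} and~\ref{thm:main} and Corollary~\ref{cor:main}, whose hard graphs are planar and have arboricity at most $2$. The upper bounds in (i)--(iv) follow from Theorem~\ref{thm:upper}. For (i), use part (b) with $d=\lceil\sqrt{\log n}\,\rceil$ if $B\le\log n$, and part (a) with $d=\lceil\sqrt B\,\rceil$ otherwise. For (ii) and (iv), use part (b) with $d=\lceil(\log n/\log\log n)^2\rceil$. For (iii), use part (a) with $d=\lceil6n^{1/T}\rceil$, so that $\ell\le T$. For (v), run the disjointness protocol on every edge, with the two neighborhoods as inputs.
\end{proof}

\section{Discussion and Open Questions}

Open Question~\ref{oq:main} is now answered for planar graphs, and for the degrees in Corollary~\ref{cor:tight}(v). For general graphs, the answer lies between $\Omega(\log n/\log\log n)$ and $\widetilde O(n^{1/3})$. We reach $\Omega(\log n)$ when $B=O(1)$, but not when $B=\Theta(\log n)$.

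\begin{oq}[\cite{AS25}]
Does triangle detection in \congestSTD require $\Omega(\log n)$ rounds?
\end{oq}

By Corollary~\ref{cor:tight}(iv), any asymptotic improvement of our bound must use graphs of arboricity at least $\log^{2-o(1)}n$. Such graphs contain cycles of length $O(\log n/\log\log n)$, which the algorithm has time to use. Our proof needs the decoy edges at a node to lead to separate parts of the network, in~\eqref{eq:indep}, and we do not know what could replace this.

A smaller gap concerns deterministic algorithms on planar graphs. For $2\le B\le n$, Theorem~\ref{thm:upper}(a) gives $O(\log n/\log B)$ rounds. Our lower bounds match this when $B=O(1)$ and when $B\ge\log^{\Omega(1)}n$.

\begin{oq}
Does deterministic triangle detection require $\Omega(\log n/\log B)$ rounds for all $B\ge2$?
\end{oq}

\appendix

\section{Detecting Any Subgraph that Contains a Cycle}\label{sec:patterns}

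In \emph{$H$-detection}, the task is to decide whether the network contains a fixed connected graph $H$ as a subgraph. If $H$ is a tree, this takes $O(1)$ rounds in \congestSTD~\cite{Even17,KR17}. Polynomial lower bounds are known for many other choices of $H$~\cite{DKO14,FGKO18,KR17}. The following theorem shows that no connected $H$ has complexity between $\omega(1)$ and $o(\log n/\log\log n)$.

\begin{theorem}\label{thm:patterns}
For every connected graph $H$ that contains a cycle, there is a constant $c>0$ with the following property. If $\Delta^T\le cM$, then every $T$-round algorithm for $H$-detection in \congest{B} has $TB\ge c\Delta$. Consequently, $H$-detection in \congestSTD requires $\Omega(\log n/\log\log n)$ rounds.
\end{theorem}

\begin{proof}
Let $H$ have $k$ nodes. We may assume $\Delta\ge2k$, as the claim is trivial otherwise when $c\le 1/(2k)$. Put $b=\lfloor(\Delta-1)/k\rfloor$ and $\delta=TB/b$. We follow the steps of Section~\ref{sec:main}.

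\emph{Fooling views.} For $1\le d<k$, a $d$-junction is a root with $d$ free edges and $\Delta-d$ branches. Its view in the regular tree has distribution $p^d_t$, given by~\eqref{eq:p} with one factor $\sigma_{t-1}$ for each free edge. Treat edges $1,\dots,d-1$ as a single \emph{bundle}, whose messages are tuples, and define $\tau^a$, $q$ and $\tau^h$ with this bundle in place of edge $1$. For $d=1$ the bundle is empty and $p=q$. Otherwise, edges $1,\dots,\Delta-1$ contain $b$ disjoint bundles of size $d-1$. They are symmetric, and by~\eqref{eq:indep} their incoming messages in round $t$ are independent given $F_t$. So the proof of Lemma~\ref{lem:kl} gives $\DD(p\fed q)\le\delta$.

Call a view fooling if~\eqref{eq:fool} holds for each of the $d$ choices of the first edge, with the other edges forming the bundle. The proof of Lemma~\ref{lem:most} bounds the failure probability by $4\delta$ for each choice, and so by $4k\delta$ in total.

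\emph{The copy of $H$.} Replace each node of $H$ of degree $d$ by a $d$-junction. Fix a node $u$, of degree $d$, and a $t$-view $r$ of $u$. Prescribe in addition all messages on the edges of $H-u$ up to round $t-1$. By Observation~\ref{ob:rect}, the probability of these messages is a product with one factor for each node of $H$.

If a neighbor $v$ of $u$ has a fooling $(t-1)$-view, its factor is at most $2\sigma_{t-1}(m_{vu}\fed m_{uv})$ times a strategy for its edges in $H-u$, and this strategy is determined by $r$. The factor of every other node of $H-u$ is itself a strategy for its edges. As in~\eqref{eq:talk}, the product of all these strategies sums to $1$ when the messages in $H-u$ are summed out from the latest round backwards. Hence
\[
\Pr\big[R_t(u)=r,\text{ and all other $(t-1)$-views are fooling}\big]\le2^kp^d_t(r).
\]
The proof of Lemma~\ref{lem:all} now shows that all views are fooling except with probability $4k^22^k\delta$.

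\emph{Finite graphs.} Form $d$-blocks from $d$-junctions as before. The $H$-gadget is a copy of $H$ made of blocks. The $d$-tree gadget is a $d$-block attached to $d$ cut-off branches. Let $\alpha$ be the largest alarm probability of a $d$-tree gadget, over all $d<k$. The proof of Lemma~\ref{lem:alarm} bounds the probability of an alarm in the $H$-gadget by $4k^22^k\delta+k2^k\alpha$.

Let $G^+$ consist of the $H$-gadget and $K=10k2^k$ tree gadgets for each $d<k$, joined by a path through one tip of each gadget and the remaining nodes. Obtain the tree $G^-$ by keeping only a spanning tree of the copy of $H$. The gadgets have $O_k(\Delta^T)$ nodes. So for small enough $c$ they fit in the graph, and their IDs are within distance $0.002$ of independent. Fixing the random bits as in the proof of Theorem~\ref{thm:main}, we get
\[
\tfrac13\le(1-\alpha)^K+0.002\qquad\text{and}\qquad\tfrac13\le4k^22^k\delta+k2^k\alpha+0.002 .
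\]
The first inequality gives $\alpha\le1.11/K$, and the second then gives $4k^22^k\delta\ge0.2$. Thus $TB=\delta b\ge c\Delta$ for small enough $c$. The bound for \congestSTD follows as in Corollary~\ref{cor:main}.
\end{proof}

\end{document}
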